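\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\bd}{\mathbf d}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\title{Weyl remainders on products: no power saving in general}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Canzani and Galkowski proved that the Weyl remainder is $O(\lambda^{n-1}/\log\lambda)$ on every product of closed Riemannian manifolds. Iosevich and Wyman conjectured that a power of $\lambda$ can always be gained. We disprove the conjecture in every dimension $n\geq3$ and for every number of factors. Given any function $F$ that grows faster than all powers of $\log\lambda$, we construct a smooth surface $\Sigma$ such that the remainder on $\Sigma\times S^d$ and on $\Sigma^m$ is not $O(\lambda^{n-1}/F(\lambda))$. In the positive direction, we improve the logarithmic bound to $O(\lambda^{n-4/3})$ on the product of a circle or round sphere with two arbitrary manifolds. The counterexamples come from small lenses that give many beams a common, prescribed, nonlinear phase.
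\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $n$, and list the eigenvalues of $-\Delta_g$ with multiplicity as $0=\lambda_0^2<\lambda_1^2\leq\dots$. This article concerns the remainder in the Weyl law
$$
N(\lambda):=\#\{j:\lambda_j\leq\lambda\}=c_M\lambda^n+E(\lambda),\qquad c_M=(2\pi)^{-n}\vol_{\R^n}(B)\vol_g(M),
$$
when $M$ is a Riemannian product. Here $B$ is the unit ball.

On any manifold $E(\lambda)=O(\lambda^{n-1})$ \cite{Ho}, and $E(\lambda)=o(\lambda^{n-1})$ if the periodic geodesics form a null set \cite{DG}. Iosevich and Wyman \cite{IW} showed that products have this last property. They conjectured that, for every product of two or more factors of positive dimension,
\begin{equation}\label{e:conj}
E(\lambda)=O(\lambda^{n-1-\delta})\qquad\text{for some }\delta>0.
\end{equation}
The best estimate known for general products is that of Canzani and Galkowski \cite[Theorem 1]{CG},
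\begin{equation}\label{e:CG}
E(\lambda)=O(\lambda^{n-1}/\log\lambda);
\end{equation}
see \cite[\S1.4]{Zh} for a recent account. Our main result shows that \eqref{e:conj} is false, and that no gain faster than all powers of the logarithm holds on all products. We write $S^d$ for the round unit sphere.

\begin{theorem}\label{t:main}
Let $\Sigma$ be a closed connected surface, and let $F>0$ satisfy $F(\lambda)/(\log\lambda)^b\to\infty$ for every $b$. There is a $C^\infty$ metric on $\Sigma$ such that each of the products
$$
M=\Sigma\times S^d\quad(d\geq1),\qquad\qquad M=\Sigma^m\quad(m\geq2)
$$
satisfies, with $n=\dim M$,
$$
\limsup_{\lambda\to\infty}\frac{N(\lambda+\lambda^{-1})-N(\lambda)}{\lambda^{n-1}/F(\lambda)}=\infty,
\qquad\qquad
\limsup_{\lambda\to\infty}\frac{|E(\lambda)|}{\lambda^{n-1}/F(\lambda)}=\infty.
$$
If $\Sigma=(\R/2\pi\Z)^2$, the metric can be chosen in any $C^\infty$ neighborhood of the flat one.
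\end{theorem}

Taking $F(\lambda)=\exp\sqrt{\log\lambda}$ gives counterexamples to \eqref{e:conj} in every dimension $n\geq3$. Two-dimensional products are flat tori, for which \eqref{e:conj} is classical.

\subsection{Power savings}
The conjecture is known for products of round spheres \cite{IW} and of Zoll manifolds \cite{Wa}, with $\delta=\frac13$ for two factors. Huang, Sogge and Taylor \cite[Theorem 1.2]{HST} showed that a power saving on $Y$ passes to $X\times Y$ for any $X$. Thus two spherical factors suffice. A single sphere has no saving to pass on. Nevertheless, one is enough if there are two other factors.

\begin{theorem}\label{t:power}
Let $M=M_1\times M_2\times S$, where $M_1,M_2$ are arbitrary smooth closed Riemannian manifolds of positive dimension, and $S$ is a circle or a round sphere of any radius. Then
$$
E(\lambda)=O(\lambda^{n-4/3}).
$$
\end{theorem}

By Theorem~\ref{t:main}, one cannot delete $M_2$ from this statement, nor let $S$ be arbitrary. A product of $m\geq3$ factors with $n<2m$ has a circle factor, so it satisfies \eqref{e:conj}. Hence, for $m\geq3$, the examples $\Sigma^m$ have the least possible dimension.

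\subsection{Application to spectral projectors}
Let $\Pi_\lambda=\mathbf 1_{[\lambda,\lambda+\lambda^{-1}]}(\sqrt{-\Delta_g})$. For $q\geq\frac{2(n+1)}{n-1}$, Sogge's estimate \cite{So} gives $\|\Pi_\lambda\|_{L^2\to L^q}=O(\lambda^{\frac{n-1}2-\frac nq})$. Zhang \cite[(1.13)]{Zh} asks whether a power can be gained on all products for windows of some length $\lambda^{-\e}$. In this range of $q$, the answer is negative for every $\e\leq1$.

\begin{corollary}
Let $M$ be as in Theorem~\ref{t:main}, with $F(\lambda)=\exp\sqrt{\log\lambda}$. For $q\geq\frac{2(n+1)}{n-1}$ and $\delta>0$, the norm $\|\Pi_\lambda\|_{L^2\to L^q}$ is not $O(\lambda^{\frac{n-1}2-\frac nq-\delta})$.
\end{corollary}

\begin{proof}
We have $\|\Pi_\lambda\|^2_{L^2\to L^\infty}\geq\operatorname{rank}\Pi_\lambda/\vol_g(M)$. Bernstein's inequality gives $\|\Pi_\lambda\|_{L^2\to L^\infty}\leq C\lambda^{n/q}\|\Pi_\lambda\|_{L^2\to L^q}$. Now apply Theorem~\ref{t:main}.
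\end{proof}

\subsection{Further improvements}
We do not decide whether $\log\lambda$ in \eqref{e:CG} can be replaced by a higher power of $\log\lambda$. At each frequency scale, a perturbation that is small in $C^k$ produces a remainder of size $\lambda^{n-1}/(\log\lambda)^{C(k)}$, and smoothness forces $k\to\infty$ along the sequence of scales. The construction also says nothing about real analytic metrics.

\subsection{Outline of the paper and ideas from the proof}
Iosevich and Wyman \cite{IW} observed that an abstract sequence containing the numbers $\sqrt{\lambda^2-l^2}$, $l\in\Z$, would allow no improvement. The difficulty is to make a smooth metric produce such frequencies with nearly maximal multiplicity. A family of closed geodesics of length $T$ gives a wave of frequency $\mu$ the phase $T\mu$, and so produces clusters along an arithmetic progression. We need a nonlinear phase. We obtain it by interference, over times longer than the Ehrenfest time.

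In \S\ref{s:words} we write a nonlinear phase as a short product of matrices $e^{i\nu\e\sigma}\in SU(2)$, whose phases are linear in the frequency $\nu$. In \S\ref{s:shears} we realize these matrices, on many two-dimensional subspaces of $L^2(\R)$ at once, by multipliers in position and in momentum. In \S\ref{s:metric} we realize the multipliers by a row of lenses between two smooth mirrors. Theorem~\ref{t:main} is proved in \S\ref{s:clusters}. Theorem~\ref{t:power} is proved independently in \S\ref{s:power}.

Several ingredients are adapted from other settings. The products in \S\ref{s:words} are a form of quantum signal processing \cite{LYC}, and the iteration in a Wiener algebra is close to that of \cite{DLNW}. The subspaces in \S\ref{s:shears} are spanned by the comb states of Gottesman, Kitaev and Preskill \cite{GKP}, and we act on them through a quantized baker's map (cf.\ \cite{BV}). Designing lenses by Abel inversion is classical \cite{Lu}. The idea of hiding a prescribed composition of shears in an iterate of a nearly trivial system comes from conservative dynamics; see \cite{BT}.

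\smallskip\noindent\emph{Notation.} Throughout \S\S\ref{s:words}--\ref{s:clusters}, $\mu_0$ is a large parameter and $\Lambda=\log\mu_0$. A quantity is \emph{negligible} if it is $O(\mu_0^{-j})$ for every $j$. We write $\equiv$ for equality up to a negligible error, and $\tO(x)$ for $O(\Lambda^Cx)$ with some $C$. All estimates are uniform in the indices involved, so sums of polynomially many negligible errors are negligible. In \S\S\ref{s:words}--\ref{s:shears} the exponents of $\Lambda$ are absolute. The fractional part of $\nu$ is $\{\nu\}$.

\section{Nonlinear phases from words in $SU(2)$}\label{s:words}

In this section we build a nonlinear phase out of linear ones. Fix $\nu_0$ and $c$ with
\begin{equation}\label{e:par}
\mu_0^{1/2}\leq\nu_0\leq\mu_0,\qquad \nu_0^{-1}\leq c\leq\Lambda^{-3},\qquad c^{-1}\in2\pi\Z,
\end{equation}
and put $\mathcal I=\{\nu\in[\nu_0,(1+c)\nu_0]:\{\nu\}\in[\frac14,\frac34]\}$. Let $X,Y,Z$ be the Pauli matrices.

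\begin{definition}
A \emph{word of length $J$} is a function $\nu\mapsto e^{i\nu\e_1\sigma_1}\cdots e^{i\nu\e_J\sigma_J}$, where $\sigma_j\in\{X,Z\}$ and $\e_j\in[-1,1]$ do not depend on $\nu$. An \emph{admissible phase} is a holomorphic function $\Phi$ on the disc $|\nu-\nu_0|<10c\nu_0$ that is real on the real axis and satisfies $|\Phi'|\leq1$.
\end{definition}

\begin{proposition}\label{p:word}
For every admissible phase $\Phi$ there is a word $W$ of length $\tO(1)$ such that $W(\nu)\equiv e^{i\Phi(\nu)Z}$ for $\nu\in\mathcal I$.
\end{proposition}

We first treat phases that depend on $\nu$ through two angles.

\begin{lemma}\label{l:synth}
Let $f:(\R/2\pi\Z)^2\to\R$ satisfy $|\partial^\alpha f|\leq C(C\Lambda^4)^{|\alpha|}\alpha!^2$ for all $\alpha$. Let $|\eta|\leq2\pi$ and $\theta(\nu)=(\nu/(c\nu_0),\eta\nu)$. There is a word $W$ of length $\tO(1)$ such that $W(\nu)\equiv e^{if(\theta(\nu))Z}$ on $[\nu_0,(1+c)\nu_0]$.
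\end{lemma}

\begin{proof}
We work in the Banach algebra of $2\times2$ matrix functions on the torus with norm
$$
\|H\|=\sum_{j\in\Z^2}|\hat H(j)|\,\omega(j),\qquad\omega(j)=\exp(\Lambda^{-3}|j|^{1/2}).
$$
The hypothesis gives $|\hat f(j)|\leq C\exp(-|j|^{1/2}/C\Lambda^2)$, so $\|fZ\|=O(\Lambda^8)$. Write $e^{ifZ}$ as a product of $O(\Lambda^8)$ equal factors. It then suffices to approximate $e^{iH}$, where $H$ is Hermitian and traceless and $\|H\|$ is less than a small absolute constant.

Fix a real $2\pi$-periodic function $h$ of Gevrey class $2$ with $h(\theta_1)=\theta_1$ on $[0,1]$. Then $\|h\|=O(1)$, and $1+ch=\nu/\nu_0$ at $\theta(\nu)$. Write each $V\in SU(2)$ as $e^{i\alpha_1Z}e^{i\alpha_2X}e^{i\alpha_3Z}$ with $|\alpha_i|\leq\pi$. Define $\tilde V$ by replacing each $\alpha_i$ with $(1+ch)\alpha_i$, so that $\|\tilde V-V\|=O(c)$. For $V,V'\in SU(2)$, $j\in\Z^2$ and $|t|\leq1$, put
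$$
U=Ve^{i(j\cdot\theta)Z/2}V',\qquad\tilde U=\tilde Ve^{i(j\cdot\theta)Z/2}\tilde V',\qquad\Omega=\tilde Ue^{it(1+ch)X}\tilde U^{-1}.
$$
The function $\Omega$ is well defined on the torus, and $\Omega(\theta(\nu))$ is a word of length $O(1+|j|)$. Conjugation by $e^{i(j\cdot\theta)Z/2}$ multiplies the off-diagonal entries by $e^{\pm ij\cdot\theta}$. Therefore
\begin{equation}\label{e:block}
\|\Omega-1-itUXU^{-1}\|\leq C(c+|t|)\,|t|\,\omega(j).
\end{equation}
If $V'=e^{i\phi Z/2}$, then $UXU^{-1}=V\big(\cos(j\cdot\theta+\phi)X-\sin(j\cdot\theta+\phi)Y\big)V^{-1}$. Replacing $V$ by $iVX$ reverses the sign of the second term. So, for $\sigma\in\{X,Y,Z\}$, the function $2\cos(j\cdot\theta+\phi)\sigma$ is a sum of two functions $UXU^{-1}$.

Expand $H$ in a real Fourier series and multiply the corresponding blocks $\Omega$ in any order. This gives a convergent product $\Pi_H$, with a bounded number of blocks for each $j$, such that $\sum|t|\omega(j)\leq C\|H\|$. By \eqref{e:block},
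$$
\|\Pi_H-1-iH\|\leq C(c+\|H\|)\|H\|.
$$
Since $\Pi_H$ takes values in $SU(2)$, we can write $e^{iH}=\Pi_He^{iH_1}$ with $H_1$ Hermitian and traceless and $\|H_1\|\leq\frac12\|H\|$. Iterating,
$$
e^{iH}=\Pi_H\Pi_{H_1}\cdots\Pi_{H_{r-1}}e^{iH_r},\qquad\|H_r\|\leq2^{-r}.
$$
Take $r=\lceil\Lambda^2\rceil$, and delete $e^{iH_r}$ and all blocks with $|j|>\Lambda^{10}$. For these blocks $\omega(j)\geq e^{\Lambda^2}$. All factors are unitary, so the product changes by at most $2^{-r}+Ce^{-\Lambda^2}$ in the supremum norm. What remains is a word of length $\tO(1)$ along $\theta(\nu)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:word}]
Let $m=\lfloor\nu\rfloor$. We treat $\Phi(\nu)-\Phi(m)$ and $\Phi(m)$ separately. Fix cutoffs of Gevrey class $2$: $\chi_1\in C_c^\infty((-1,2))$ equal to $1$ on $[0,1]$, and $\chi_2\in C_c^\infty((0,1))$ equal to $1$ on $[\frac14,\frac34]$.

The function $\Phi(\nu_0+c\nu_0u)-\Phi(\nu_0+c\nu_0u-y)$ is holomorphic and bounded by $2$ for $|u|<3$, $|y|<2$. Multiply it by $\chi_1(u)\chi_2(y)$, and extend it periodically in $\theta_1=u$, $\theta_2=2\pi y$. Lemma~\ref{l:synth} with $\eta=2\pi$ then gives a word for $e^{i(\Phi(\nu)-\Phi(m))Z}$ on $\mathcal I$.

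For $|m-\nu_0|\leq2c\nu_0$, the Taylor polynomial of $\Phi$ at $\nu_0$ of degree $r=\lceil\Lambda^2\rceil$ approximates $\Phi(m)$ with negligible error. Let $Q$ be the product of the primes $p\leq2\Lambda^4$. By Chebyshev's bound, $Q\geq e^{\Lambda^4}$. Expand the polynomial in powers of $m$ and round its coefficients to $2\pi Q^{-1}\Z$. The error is at most $2\pi(r+1)(2\nu_0)^r/Q$, which is negligible. Hence $\Phi(m)\equiv2\pi P(m)/Q$ for a polynomial $P$ with integer coefficients. Choose integers $a_p$ with $\sum_pa_p/p\in Q^{-1}+\Z$. Then
$$
e^{2\pi iP(m)Z/Q}=\prod_pe^{2\pi i\{a_pP(m)/p\}Z},
$$
and the factor indexed by $p$ depends only on $m$ modulo $p$. On $\mathcal I$ it equals $e^{if_p(2\pi\nu/p)Z}$, where
$$
f_p(\theta_2)=2\pi\sum_{m'\in\Z}\{a_pP(m')/p\}\,\chi_2\big(\tfrac{p\theta_2}{2\pi}-m'\big).
$$
Each $f_p$ satisfies the hypothesis of Lemma~\ref{l:synth}. Concatenating the resulting $O(\Lambda^4)$ words completes the proof.
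\end{proof}

\section{Realizing words by shears}\label{s:shears}

In this section we make a word act on many copies of $\mathbb C^2$ inside $L^2(\R_x)$. We keep \eqref{e:par}, and write $\xi=-i\nu^{-1}\partial_x$.

\begin{proposition}\label{p:shear}
There is an absolute constant $C_0$ such that the following holds with $R=6\lceil\Lambda^{C_0}\rceil$. For every admissible phase $\Phi$ there are a subspace $\mathcal H\subset L^2(\R)$ with $\dim\mathcal H\geq\nu_0/R$, and real functions $G_0,\dots,G_{R-1}\in C^\infty(\R)$ with
\begin{equation}\label{e:G}
|G_j^{(i)}|\leq C_iR^{i+3}\quad\text{on }[-3R,3R],\qquad i\geq0,
\end{equation}
which have the following property. For $\nu\in\mathcal I$ and a unit vector $f_0^-\in\mathcal H$, define
$$
f_j^+=e^{i\nu G_j(x)}f_j^-,\qquad f_{j+1}^-=e^{-i\nu\xi^2/2}f_j^+.
$$
Then $\mathbf 1_{|x|>R}f_j^\pm$ and $\mathbf 1_{|\xi|>R}f_j^\pm$ are negligible in $L^2$, and $f_R^-\equiv e^{i\Phi(\nu)}f_0^-$.
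\end{proposition}

A \emph{shear} is an operator $e^{i\nu G(x)}$ or $e^{i\nu G(\xi)}$ with $G$ real. If $G$ is a polynomial of degree at most two, the shear maps Gaussians to Gaussians. Their means and covariances in $(x,\xi)$ then move by the affine map $(x,\xi)\mapsto(x,\xi+G'(x))$ or $(x,\xi)\mapsto(x-G'(\xi),\xi)$, respectively. The same is true up to a negligible error if $G$ agrees with such a polynomial within $\Lambda/4$ standard deviations of the mean. Indeed, the Gaussian is negligible elsewhere and the multipliers have modulus one.

Put $D=\lceil\Lambda^2\rceil$ and $A=2D+3$. Let $K=A^b$ be the largest power of $A$ not exceeding $\nu_0/A^2$. For each string $\bd=(d_1,\dots,d_b)$ of integers with $|d_i|\leq D$, define
$$
e_\bd(x)=(2\pi s^2)^{-1/4}e^{-(x-x_\bd)^2/4s^2},\qquad x_\bd=\sum_id_iA^{-i},\qquad s=\frac1{K\Lambda}.
$$
The centers are $K^{-1}$-separated, so the $e_\bd$ are orthonormal up to negligible errors. The standard deviation of $e_\bd$ is $s$ in $x$, and $1/(2\nu s)\leq1/(A\Lambda)$ in $\xi$. Fix a smooth $2\pi$-periodic real function $\mathfrak s$ that equals $(-1)^j$ on $[\pi j-1,\pi j+1]$ for each $j\in\Z$.

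The first lemma reads the last digit of $\bd$.

\begin{lemma}\label{l:Z}
For $|\e|\leq1$ there is a product of $O(\Lambda)$ shears, with functions $G$ independent of $\nu$ and $\bd$, that maps each $e_\bd$ to $e^{i\nu\e(-1)^{d_b}}e_\bd$ up to a negligible error. Up to negligible errors, all intermediate states are Gaussians with means and standard deviations $\tO(1)$.
\end{lemma}

\begin{proof}
Choose a compactly supported smooth $G$ such that $G(y)=dy$ when $|y-d|\leq\frac12-\frac1{2A}$, for each integer $|d|\leq D$, and such that $|G^{(i)}|\leq C_iA^{i+2}$. Let $\mathcal B$ be the operator that applies $e^{i\nu G(Ax)/A}$, then $e^{i\nu G(\xi)/A}$, and then a product of six quadratic shears that realizes $(x,\xi)\mapsto(Ax,\xi/A)$. Such shears exist, with coefficients at most $A$, because
$$
\begin{pmatrix}A&0\\0&A^{-1}\end{pmatrix}=w(A)w(-1),\qquad w(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-t^{-1}&1\end{pmatrix}\begin{pmatrix}1&t\\0&1\end{pmatrix}.
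$$
Where $|Ax-d|$ and $|\xi|$ are at most $\frac12-\frac1{2A}$, the corresponding classical map is
$$
(x,\xi)\mapsto(Ax-d,(\xi+d)/A).
$$
We claim that for $0\leq j\leq b-1$ the state $\mathcal B^je_\bd$ is, up to a negligible error, a Gaussian with mean
$$
\Big(\sum_{i>j}d_iA^{j-i},\ \sum_{i\leq j}d_iA^{i-j-1}\Big)
$$
and standard deviations $A^js$ and $A^{-j}/(2\nu s)$. Suppose this holds for some $j\leq b-2$. The means of $Ax-d_{j+1}$ and of $\xi$ have modulus at most $D/(A-1)\leq\frac12-\frac1A$, and their standard deviations are at most $1/(A\Lambda)$. So both shears involving $G$ act as linear ones, and the claim follows for $j+1$.

For $j=b-1$, the variable $Ax$ has mean $d_b$ and standard deviation $1/\Lambda$. Thus the product $\mathcal B^{1-b}e^{i\nu\e\mathfrak s(\pi Ax)}\mathcal B^{b-1}$ has the required properties, since $b\leq\Lambda$.
\end{proof}

For $\bd'=(d_1,\dots,d_{b-1})$, define
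$$
\psi^0_{\bd'}=\sum_{|d|\leq D,\ d\text{ even}}e^{-d^2/4\Lambda^2}e_{(\bd',d)},\qquad
\psi^1_{\bd'}=\sum_{|d|\leq D,\ d\text{ odd}}e^{-d^2/4\Lambda^2}e_{(\bd',d)}.
$$
In the basis $(\psi^0_{\bd'},\psi^1_{\bd'})$, the product in Lemma~\ref{l:Z} acts as $e^{i\nu\e Z}$ up to a negligible error. The next lemma supplies $e^{i\nu\e X}$.

\begin{lemma}\label{l:X}
For $\nu\in\mathcal I$ we have $e^{i\nu\e\mathfrak s(\nu_0\xi/K)}(\psi^0_{\bd'}\pm\psi^1_{\bd'})\equiv e^{\pm i\nu\e}(\psi^0_{\bd'}\pm\psi^1_{\bd'})$.
\end{lemma}

\begin{proof}
Extending the sums to all $d\in\Z$ makes a negligible change. Put $\tau=\nu\xi/K$. By Poisson summation, the Fourier transform of $\psi^0_{\bd'}\pm\psi^1_{\bd'}$ then has modulus proportional to
$$
e^{-\tau^2/\Lambda^2}\sum_je^{-\Lambda^2(\tau-\pi j)^2},
$$
where $j$ is even for the sign $+$ and odd for the sign $-$. This is negligible unless $|\tau|\leq\Lambda^2$ and $|\tau-\pi j|\leq\frac12$ for one such $j$. In that case $|\nu_0\xi/K-\tau|\leq c\Lambda^2\leq\frac12$, and so $\mathfrak s(\nu_0\xi/K)=\pm1$.
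\end{proof}

We can now prove the proposition.

\begin{proof}[Proof of Proposition~\ref{p:shear}]
Call $\mathcal S_G=e^{-i\nu\xi^2/2}e^{i\nu G(x)}$ a \emph{step}, and let $\mathcal S=\mathcal S_{-x^2/2}$. Then $\mathcal S^{-1}x\mathcal S=\xi$ and $\mathcal S^{-1}\xi\mathcal S=\xi-x$. This linear map has order six, so $\mathcal S^6$ is a scalar $\zeta$ of modulus one. By rescaling $x$, we see that $\zeta$ is independent of $\nu$. Hence every shear is, up to the factor $\zeta$, a product of six steps:
$$
\mathcal S^5\mathcal S_{G-x^2/2}=\zeta e^{i\nu G(x)},\qquad\mathcal S^4\mathcal S_{G-x^2/2}\mathcal S=\zeta e^{i\nu G(\xi)}.
$$
The intermediate states in these products are images of the state before or after the shear under a fixed finite set of products of quadratic shears.

Apply Proposition~\ref{p:word} to $\Phi-\frac R6\arg\zeta$. The bound on the length of the word does not depend on $C_0$. Realize its letters by Lemmas~\ref{l:Z} and~\ref{l:X}. For $C_0$ large this uses at most $R/6$ shears, and we add shears with $G=0$ to reach exactly $R/6$. The resulting $R$ steps map each $\psi^0_{\bd'}$ to $e^{i\Phi(\nu)}\psi^0_{\bd'}$ up to a negligible error.

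Let $\mathcal H$ be the span of the $\psi^0_{\bd'}$. These are orthogonal up to negligible errors and have norms comparable to $\Lambda^{1/2}$, so the conclusion extends to unit vectors of $\mathcal H$. Also
$$
\dim\mathcal H=(A-2)^{b-1}\geq\tfrac12A^{b-1}\geq\tfrac12\nu_0A^{-4}.
$$
Up to negligible errors, every intermediate state is a combination, with bounded coefficients, of at most $\mu_0$ Gaussians whose means and standard deviations are $\tO(1)$. For $C_0$ large this gives the localization in $x$ and $\xi$. The bound \eqref{e:G} holds for $C_0$ large because $\nu_0/K\leq A^3$.
\end{proof}

\section{Realizing shears by a metric}\label{s:metric}

This section constructs the metric at one frequency scale. Let $\mathcal C=(\R/2\pi\Z)_\theta\times(-\ell,\ell)_z$, with flat Laplacian $\Delta_0$. For $g=\rho\,(d\theta^2+dz^2)$ we have $\Delta_g=\rho^{-1}\Delta_0$.

\begin{proposition}\label{p:metric}
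Let $k\geq1$ be an integer and $0<\ell,\delta<\frac12$. There is $a>0$ such that, for all large $\mu_0$, there are $T\in[1,\Lambda^a]$ and $c,\gamma\in[\Lambda^{-a},\Lambda^{-1}]$ with the following property.

Let $\Psi$ be holomorphic on $|\mu-\mu_0|<\mu_0/\Lambda$ and real on the real axis, with $\Psi'(\mu_0)=T$ and $|\Psi''|\leq\Lambda T/\mu_0$. Then there is a real $\rho$ with $\rho-1\in C_c^\infty(\mathcal C)$ and $\|\rho-1\|_{C^k}\leq\delta$ such that, whenever
\begin{equation}\label{e:target}
\mu\in[\mu_0,(1+c)\mu_0],\qquad\{\gamma\mu\}\in[\tfrac14,\tfrac34],\qquad\Psi(\mu)\in2\pi\Z,
\end{equation}
there is a subspace of $C_c^\infty(\mathcal C)$ of dimension at least $\mu_0\Lambda^{-a}$ on which
$$
\|(\Delta_g+\mu^2)u\|_{L^2}\leq\Lambda^a\|u\|_{L^2}.
$$
\end{proposition}

The proof occupies the rest of the section. Constants and exponents may now depend on $k,\ell,\delta$.

\subsection{Two one-dimensional lemmas}
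The first lemma prescribes the action integral of a potential.

\begin{lemma}\label{l:abel}
Let $q_0$ be smooth on a compact interval, with $q_0'>0$ and range $I$. Let $I'$ be a compact interval in the interior of $I$. If $\Theta\in C^\infty(I;\R)$ and $\|\Theta\|_{C^{k+1}}$ is small, there is a smooth $q$, equal to $q_0$ near the endpoints, such that $q'\geq\frac12\min q_0'$, $\|q-q_0\|_{C^k}\leq C\|\Theta\|_{C^{k+1}}$, and
$$
\int\big((q-y)_+^{1/2}-(q_0-y)_+^{1/2}\big)\,dt=\Theta(y),\qquad y\in I'.
$$
Each derivative of $q$ is bounded by a polynomial in the $C^j$ norms of $\Theta$.
\end{lemma}

\begin{proof}
Take cutoffs $\chi_1,\chi_2$ supported in the interior of $I$, with $\chi_1=1$ on $I'$ and $\chi_2=1$ on the convex hull of $\supp\chi_1$. Put
$$
\tau(y)=\frac2\pi\chi_2(y)\int_y^\infty(\chi_1\Theta)'(u)(u-y)^{-1/2}du.
$$
Then $\|\tau\|_{C^j}\leq C_j\|\Theta\|_{C^{j+1}}$. Let $q$ be the inverse function of $q_0^{-1}+\tau$; it satisfies the stated bounds. After a change of variables and an integration by parts, the integral in the statement equals $-\frac12\int_y^\infty(y'-y)^{-1/2}\tau(y')dy'$. For $y\in I'$ the factor $\chi_2$ can be omitted here. Since $\int_y^u(y'-y)^{-1/2}(u-y')^{-1/2}dy'=\pi$, the result is $\Theta(y)$.
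\end{proof}

The second lemma is Langer's approximation at a turning point; cf.\ \cite[Chapter 11]{Ol}.

\begin{lemma}\label{l:wkb}
Let $\mu\asymp\mu_0$, and let $q(t)-y=(t-t_y)p(t)$ on $[t_-,t_+]$, with $p>0$ and $t_-<t_y<t_+$. Suppose that $t_+-t_-$, $1/(t_y-t_-)$, $1/p$, $p$ and each derivative of $p$ are $\tO(1)$. Then there is a smooth $v$, vanishing near $t_-$, with $\|v''+\mu^2(q-y)v\|_{L^2}=\tO(1)$. For each fixed $C$, on $t\geq t_y+\Lambda^{-C}$ it satisfies
$$
v(t)=(q-y)^{-1/4}\cos\Big(\mu\int_{t_y}^t(q-y)^{1/2}dt'-\frac\pi4\Big)+\tO(\mu^{-1}).
$$
The error is still $\tO(\mu^{-1})$ after applying $\mu^{-1}\partial_t$.
\end{lemma}

\begin{proof}
Let $\zeta(t)=(t-t_y)\big(\frac32\int_0^1\sqrt{u\,p(t_y+u(t-t_y))}\,du\big)^{2/3}$. Then $\zeta\zeta'^2=q-y$, and $1/\zeta'$ and the derivatives of $\zeta$ are $\tO(1)$. The function $v=\sqrt\pi\mu^{1/6}\zeta'^{-1/2}\operatorname{Ai}(-\mu^{2/3}\zeta)$ solves
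$$
v''+\mu^2(q-y)v=\zeta'^{1/2}(\zeta'^{-1/2})''\,v.
$$
The bound $|\operatorname{Ai}(x)|\leq C|x|^{-1/4}$ gives $\|v\|_{L^2}=\tO(1)$. The asymptotics of $\operatorname{Ai}$ and $\operatorname{Ai}'$ give the stated formula. They also show that $v$ and $v'$ are negligible for $t\leq(t_-+t_y)/2$, where we cut $v$ off.
\end{proof}

\subsection{The mirrors}
Let $R$ be as in Proposition~\ref{p:shear}, and set
$$
w=R^{-2},\qquad\beta=R^{-4k-4},\qquad\epsilon=R\beta,\qquad\gamma=w\beta R^{-2},\qquad\nu_0=\gamma\mu_0.
$$
Fix $\chi_0\in C_c^\infty((\frac\ell5,\frac{4\ell}5);[0,1])$ equal to $1$ on $[\frac{2\ell}5,\frac{3\ell}5]$. Fix $\varphi_0\in(0,\frac\pi4)$, independent of $\mu_0$, so small that
$$
q_1(z)=1-\chi_0(|z|)\big(\sin^2\varphi_0+\epsilon(|z|-\tfrac\ell2)\big)
$$
satisfies $\|q_1-1\|_{C^k}\leq\delta/2$ for large $\mu_0$. With $y_0=\cos^2\varphi_0$, we have $q_1-y_0=\epsilon(\frac\ell2-z)$ on $[\frac{2\ell}5,\frac{3\ell}5]$, and $q_1-y_0\geq\epsilon(\frac\ell2-z)$ on $[0,\frac\ell2]$.

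For $|y-y_0|\leq4\beta$, let $S_1(y)=\int_0^{3\ell/5}(q_1-y)_+^{1/2}dz$. On $[0,\frac{2\ell}5]$ we have $q_1-y\geq\epsilon\ell/20$. The rest of the integral equals $\frac2{3\epsilon}(y_0+\frac{\epsilon\ell}{10}-y)^{3/2}$. Hence
$$
S_1^{(j)}=O(\epsilon^{1/2-j})\quad(j\geq1),\qquad-S_1'(y_0)\asymp\epsilon^{-1/2}.
$$
Choose $h\in2\pi/R+2\pi\Z$ with $|h+4\cos\varphi_0\,S_1'(y_0)|\leq\pi$. Put $T_0=2S_1(y_0)+h\cos\varphi_0$ and $T=RT_0$, so that $1\leq T=\tO(1)$. Write $y=\cos^2\varphi$ with $\varphi$ near $\varphi_0$, and define $S(y)$ by
\begin{equation}\label{e:mirror}
2S(\cos^2\varphi)+h\cos\varphi=T_0-\frac w{2\beta}(\varphi-\varphi_0)^2.
\end{equation}
The difference $S-S_1$ vanishes at $y_0$, and its derivative there is $O(1)$. Its derivatives of order $j\geq2$ are $O(\epsilon^{1/2-j}+w/\beta)$. Therefore
$$
\Theta(y')=R\beta^{-1/2}(S-S_1)(y_0+\beta y')
$$
is $O(R^{-1/2})$ in $C^j([-4,4])$ for every $j$.

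In the variable $t=R(\frac\ell2-z)$ we have $q_1=y_0+\beta t$ for $|t|\leq4$. Apply Lemma~\ref{l:abel} with $q_0(t)=t$, $I=[-4,4]$ and $I'=[-2,2]$. Undoing the rescaling and extending evenly in $z$, we obtain a function $q(z)$, equal to $q_1$ for $\big||z|-\frac\ell2\big|\geq4/R$, such that $\|q-q_1\|_{C^k}=O(\beta R^k)$ and
$$
\int_0^{3\ell/5}(q-y)_+^{1/2}dz=S(y),\qquad|y-y_0|\leq2\beta.
$$
For these $y$, Lemma~\ref{l:wkb} applies to $q$ on $0\leq z\leq\frac{3\ell}5$, with $t=-z$ and $p\geq\epsilon/4$. Note that $q=1$ for $|z|\leq\ell/5$.

\subsection{The lenses}
Let $c$ be the largest number with $c^{-1}\in2\pi\Z$ and $c\leq\gamma/(10\Lambda T)$. Then \eqref{e:par} holds, and $T,c,\gamma$ have been chosen independently of $\Psi$. The function
$$
\Phi(\nu)=\Psi(\nu/\gamma)-T\nu/\gamma+\pi R/2
$$
is an admissible phase. Let $\mathcal H$ and $G_j$ be given by Proposition~\ref{p:shear}, and put
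$$
\Gamma_j(L)=\gamma\,G_j\big(R(L/w-5)\big).
$$
Apply Lemma~\ref{l:abel} with $q_0(t)=e^{2t}$, $I=[4,64]$, $I'=[9,49]$ and $\Theta(y)=\Gamma_j(w\sqrt y)/(2w)$. By \eqref{e:G}, $\|\Theta\|_{C^i}=O(\beta R^{2i+1})$. Divide the resulting function by $e^{2t}$ and set $r=we^t$. This gives $\rho_j(r)$, equal to $1$ outside $[2w,8w]$, such that for $3w\leq L\leq7w$ and $r\geq8w$,
\begin{equation}\label{e:lens}
\int_0^r\big(r'^2\rho_j(r')-L^2\big)_+^{1/2}\frac{dr'}{r'}=S_L(r)+\tfrac12\Gamma_j(L),\qquad S_L(r):=\sqrt{r^2-L^2}-L\arccos\frac Lr.
\end{equation}
As a radial function on the plane, $\rho_j-1$ has $C^k$ norm $O(w^{-k}\beta R^{2k+3})=O(R^{-1})$.

Put $\theta_j=2\pi j/R$. Define $\rho=\rho_j$ on the disc of radius $8w$ centered at $(\theta_j,0)$, for $0\leq j<R$, and $\rho=q(z)$ elsewhere. The discs are disjoint, $\rho-1\in C_c^\infty(\mathcal C)$, and $\|\rho-1\|_{C^k}\leq\delta$ for large $\mu_0$.

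\subsection{Beams}
Fix $\mu$ satisfying \eqref{e:target}, so that $\nu=\gamma\mu\in\mathcal I$. On $L^2(\R_\varphi)$ let $L=-i\mu^{-1}\partial_\varphi$. A rescaled, translated and modulated Fourier transform identifies $L^2(\R_x)$ unitarily with $L^2(\R_\varphi)$ in such a way that
$$
x=R(L/w-5),\qquad\xi=-R(\varphi-\varphi_0)/\beta.
$$
Indeed, both pairs have commutator $i/\nu$. Under this identification $\nu G_j(x)=\mu\Gamma_j(L)$ and $\nu\xi^2=\mu w(\varphi-\varphi_0)^2/\beta$.

Fix $\chi\in C_c^\infty((-\frac32,\frac32))$ equal to $1$ on $[-1,1]$. Take a unit vector of $\mathcal H$, and replace the states $f_j^\pm$ of Proposition~\ref{p:shear} by
$$
(-ie^{i\mu T_0})^j\,\chi\big((\varphi-\varphi_0)/\beta\big)\,\chi(L/w-5)\,f_j^\pm.
$$
We keep the same names for these \emph{amplitudes}. The cutoffs change the states negligibly. By \eqref{e:mirror}, and since $(-i)^Re^{i\mu T}e^{i\Phi(\nu)}=e^{i\Psi(\mu)}=1$,
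\begin{equation}\label{e:chain}
f_j^+\equiv e^{i\mu\Gamma_j(L)}f_j^-,\qquad f_{j+1}^-\equiv-ie^{i\mu(2S(\cos^2\varphi)+h\cos\varphi)}f_j^+,\qquad f_R^-\equiv f_0^-.
\end{equation}
The amplitudes are supported in $|\varphi-\varphi_0|<2\beta$. Their Fourier transforms are negligible and rapidly decreasing outside $3w\leq L\leq7w$. On these ranges all functions involved have polynomially bounded derivatives. So, by interpolation, \eqref{e:chain} also holds pointwise, in $\varphi$ or on the Fourier side.

Let $(r,\phi)$ be polar coordinates in the $(\theta,z)$ plane. For an amplitude $f$, define the beam
$$
Bf(\theta,z)=\mu^{1/2}\int e^{i\mu(\theta\cos\varphi+z\sin\varphi)}f(\varphi)\,d\varphi=\mu^{1/2}\int e^{i\mu r\cos(\phi-\varphi)}f(\varphi)\,d\varphi.
$$
It solves $(\Delta_0+\mu^2)Bf=0$, and Plancherel's theorem gives
\begin{equation}\label{e:planch}
\int_\R|Bf(\theta,z)|^2d\theta=2\pi\int\frac{|f(\varphi)|^2}{\sin\varphi}\,d\varphi.
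\end{equation}
Let $\kappa$ be a smooth cutoff on the circle, equal to $1$ on $|t|\leq\varphi_0/4$ and supported in $|t|\leq\varphi_0/2$. Put $\kappa_+(t)=\kappa(t)$ and $\kappa_-(t)=\kappa(t-\pi)$. Define $B^\pm f$ by inserting $\kappa_\pm(\phi-\varphi)$ in the integral for $Bf$. Set $r_1=8w/\sin(\varphi_0/5)$.

In the strip $|z|\leq1$, the functions $Bf$ and $B^\pm f$ (the latter for $r\geq r_1$) are negligible outside the tube
$$
|\theta\sin\varphi_0-z\cos\varphi_0|\leq8w.
$$
This holds with all derivatives, and with rapid decay in $\theta$. To see it, write $f$ as $\chi((\varphi-\varphi_0)/\beta)$ times a superposition of the functions $e^{i\mu L\varphi}$ with $|L|\leq7w$. Outside the tube, since $\beta\ll w$, the derivative $L-\theta\sin\varphi+z\cos\varphi$ of the phase has modulus at least $w(1+|\theta|)/C$. We may therefore integrate by parts in $\varphi$.

For $r\geq r_1$, the tube lies within angle $\varphi_0/5$ of the directions $\varphi_0$ and $\varphi_0+\pi$. Consequently, in the strip and for $r\geq r_1$, $B^\pm f$ agrees with $Bf$ on $\pm z>0$ and with $0$ on $\pm z<0$, up to errors that are negligible with all derivatives. In particular, $(\Delta_0+\mu^2)B^\pm f$ is negligible there.

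\subsection{Proof of Proposition~\ref{p:metric}}
We pass the beams through the lenses, reflect them at the mirrors, and glue the pieces. Write $u\approx v$ on a region if $u-v$ and $\mu^{-1}\partial(u-v)$ are $\tO(\mu^{-1})$ in $L^2$ there. Here $\partial=\partial_r$ on annuli and $\partial=\partial_z$ on strips. If $u\approx v$ where a cutoff in $r$ or $z$ of scale $w$ varies, then the commutator of $\Delta_0$ with that cutoff, applied to $u-v$, is $\tO(1)$ in $L^2$.

\smallskip\noindent\emph{Passing through a lens.} Center the coordinates at $(\theta_j,0)$. The operator $B^\pm$ is a convolution on each circle. It multiplies the mode $e^{im\varphi}$ by $\mu^{1/2}\int\kappa_\pm(t)e^{i\mu(r\cos t-Lt)}dt$, where $L=m/\mu$. For $3w\leq L\leq7w$, the only critical point is $-\arcsin(L/r)$ for the sign $+$, and $\pi+\arcsin(L/r)$ for the sign $-$. So, for an amplitude $f=\sum c_me^{im\varphi}$, stationary phase gives, on $r_1\leq r\leq2r_1$,
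\begin{equation}\label{e:debye}
B^\pm f\approx\sqrt{2\pi}\sum_{3w\leq L\leq7w}i^mc_m(r^2-L^2)^{-1/4}e^{\pm i(\mu S_L(r)-\pi/4)}e^{im\phi}.
\end{equation}
With $t=\log r$,
$$
(\Delta_0+\mu^2\rho_j)\big(v(t)e^{im\phi}\big)=r^{-2}\big(v''+\mu^2(r^2\rho_j-L^2)v\big)e^{im\phi}.
$$
Let $v_m$ be given by Lemma~\ref{l:wkb} for this equation on $w\leq r\leq2r_1$, and extend it by zero to $r\leq w$. With $c_m$ the coefficients of $f_j^-$, put
$$
V_j=2\sqrt{2\pi}\sum_{3w\leq L\leq7w}i^mc_me^{i\mu\Gamma_j(L)/2}v_m(\log r)e^{im\phi}.
$$
By orthogonality in $\phi$, $(\Delta_0+\mu^2\rho_j)V_j=\tO(1)$ in $L^2$. By \eqref{e:lens}, \eqref{e:chain} and \eqref{e:debye}, we have $V_j\approx B^-f_j^-+B^+f_j^+$ on $r_1\leq r\leq2r_1$. Define
$$
U_j=\chi(r/r_1)V_j+(1-\chi(r/r_1))(B^-f_j^-+B^+f_j^+).
$$
In the strip $|z|\leq6r_1$, this function is negligible at distances larger than $Cw$ from its center. In particular, it is negligible on the other lenses. Periodize $U_j$ in $\theta$ and, for odd $j$, reflect it in $z=0$. Then $(\Delta_0+\mu^2\rho)U_j=\tO(1)$ in $L^2(\{|z|\leq6r_1\})$.

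\smallskip\noindent\emph{Reflection at a mirror.} Let $B_jf$ be the periodization of $Bf(\theta-\theta_j,z)$. With $\cos\varphi_m=m/\mu$, Poisson summation gives
$$
B_jf=\mu^{-1/2}\sum_m\frac{f(\varphi_m)}{\sin\varphi_m}e^{im(\theta-\theta_j)}e^{i\mu z\sin\varphi_m}.
$$
The points $\varphi_m$ are $\mu^{-1}$-separated and $\|f'\|_{L^2}=O(\mu)$, so $\mu^{-1}\sum_m|f(\varphi_m)|^2=O(1)$. Apply Lemma~\ref{l:wkb} to $q(z)$ with $y=\cos^2\varphi_m$, and multiply the result by $2(\sin\varphi_m)^{1/2}e^{i\mu S(y)-i\pi/4}$. This gives a function $\tilde v_m$, supported in $0\leq z<\frac{3\ell}5$, such that
$$
\tilde v_m(z)=e^{i\mu z\sin\varphi_m}-ie^{2i\mu S(y)}e^{-i\mu z\sin\varphi_m}+\tO(\mu^{-1}),\qquad0\leq z\leq\ell/5.
$$
Define $W_j$ on $z>0$ by replacing $e^{i\mu z\sin\varphi_m}$ with $\tilde v_m(z)$ in the series for $B_jf_j^+$. By orthogonality in $\theta$, $(\Delta_0+\mu^2\rho)W_j=\tO(1)$ in $L^2(\{z\geq3r_1\})$. Since $h\in\theta_{j+1}-\theta_j+2\pi\Z$, the second relation in \eqref{e:chain} gives
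\begin{equation}\label{e:match}
W_j(\theta,z)\approx B_jf_j^+(\theta,z)+B_{j+1}f_{j+1}^-(\theta,-z),\qquad3r_1\leq z\leq6r_1.
\end{equation}
Extend $W_j$ by zero to $z<0$ and, for odd $j$, reflect it in $z=0$.

\smallskip\noindent\emph{Gluing.} Put
$$
u=\chi\Big(\frac z{3r_1}\Big)\sum_{j=0}^{R-1}U_j+\Big(1-\chi\Big(\frac z{3r_1}\Big)\Big)\sum_{j=0}^{R-1}W_j\ \in C_c^\infty(\mathcal C).
$$
On $3r_1\leq z\leq6r_1$, the sum of the $U_j$ agrees, up to a negligible error, with the sum over even $j$ of the right side of \eqref{e:match}. The same holds on the reflected strip, with odd $j$. There we use that $R$ is even, $\theta_R=2\pi$, and $f_R^-\equiv f_0^-$. Thus $\sum U_j\approx\sum W_j$ wherever the cutoff varies, and
$$
\|(\Delta_0+\mu^2\rho)u\|_{L^2}=\tO(1).
$$
On the set $2r_1\leq z\leq3r_1$, $|\theta|\leq\pi/R$, we have $u\equiv Bf_0^+$, and this set contains the corresponding part of the tube. By \eqref{e:planch}, $\|u\|_{L^2}^2\geq r_1$.

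The function $u$ depends linearly on the chosen vector of $\mathcal H$, and $\dim\mathcal H\geq\gamma\mu_0/R$. Since $\frac12\leq\rho\leq\frac32$, the proposition follows for $a$ large enough. \qed

\section{Eigenvalue clusters on products}\label{s:clusters}

We now combine infinitely many frequency scales to prove Theorem~\ref{t:main}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Start with a smooth metric $g_0$ on $\Sigma$ that contains a flat cylinder $(\R/2\pi\Z)\times(0,1)$. On the torus, take the flat metric. Choose disjoint subcylinders $\mathcal C_k$, $k\geq1$, of half-widths $2^{-k-2}$. Fix an integer $k_0\geq0$ and $0<\delta<\frac12$. On $\mathcal C_k$ we apply Proposition~\ref{p:metric} with a large $\mu_0=\mu_k$ and a phase $\Psi$ specified below. This gives $\rho^{(k)}$ with $\|\rho^{(k)}-1\|_{C^{k+k_0}}\leq2^{-k}\delta$. The metric
$$
g=\Big(1+\sum_k(\rho^{(k)}-1)\Big)g_0
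$$
is smooth, and is as close to $g_0$ as we wish.

The quasimodes at level $k$ are supported in $\mathcal C_k$, so the other levels do not affect them. By the spectral theorem, for each $\mu$ satisfying \eqref{e:target},
\begin{equation}\label{e:cluster}
-\Delta_g\text{ has at least }\mu_0\Lambda^{-a}\text{ eigenvalues in }[\mu^2-\Lambda^a,\mu^2+\Lambda^a].
\end{equation}
The first two conditions in \eqref{e:target} hold on $\asymp c\gamma\mu_0$ intervals of length $1/(2\gamma)\geq\Lambda/2$.

\smallskip\noindent\emph{Even $k$.} Take $\Psi(\mu)=-4\pi\lceil T\rceil\sqrt{\varkappa^2-\mu^2}$, with $\varkappa$ determined by $\sqrt{\varkappa^2-\mu_0^2}=4\pi\lceil T\rceil\mu_0/T$. Then $\Psi'(\mu_0)=T$, $\Psi''=O(T/\mu_0)$, and $\varkappa\asymp\mu_0$. Given $d$, consider the numbers $\mu$ with
$$
\mu^2=\varkappa^2-\big(l+\tfrac{d-1}2\big)^2,\qquad l\in\mathbb N.
$$
They satisfy $\Psi(\mu)\in2\pi\Z$, and their spacing near $\mu_0$ is comparable to $1$. So $\asymp c\mu_0$ of them satisfy \eqref{e:target}, all with $l\asymp\mu_0$. The eigenvalue $l(l+d-1)$ of $S^d$ has multiplicity $\asymp\mu_0^{d-1}$, and $\mu^2+l(l+d-1)=\varkappa^2-(d-1)^2/4$. By \eqref{e:cluster}, the product $\Sigma\times S^d$ has at least $C^{-1}c\Lambda^{-a}\mu_0^{d+1}$ eigenvalues within $\Lambda^a$ of this number.

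\smallskip\noindent\emph{Odd $k$.} Take $\Psi(\mu)=T\mu^2/(2\mu_0)$, and put $Q=4\pi\mu_0/T$. The condition $\Psi(\mu)\in2\pi\Z$ says that $\mu^2=Qj$ for an integer $j$. There are $\asymp cT\mu_0$ integers $j$ for which \eqref{e:target} holds, and they lie in an interval of length $O(cT\mu_0)$. The corresponding intervals in \eqref{e:cluster} are disjoint. By the pigeonhole principle, some integer $j_*$ is the sum of $m$ of these integers in at least $C^{-1}(cT\mu_0)^{m-1}$ ordered ways. Hence $\Sigma^m$ has at least $C^{-1}c^{m-1}\Lambda^{-am}\mu_0^{2m-1}$ eigenvalues within $m\Lambda^a$ of $Qj_*\asymp\mu_0^2$.

\smallskip
In both cases, at least $\mu_0^{n-1}\Lambda^{-C}$ frequencies of $M$ lie in an interval of length $\tO(\mu_0^{-1})$. Subdividing it, we find $\lambda\asymp\mu_0$ with
$$
N(\lambda+\lambda^{-1})-N(\lambda)\geq\lambda^{n-1}(\log\lambda)^{-C'},
$$
where $C'$ does not depend on $\mu_0$. The main term of the Weyl law changes by $O(\lambda^{n-2})$ on this window. So $|E|\geq\frac13\lambda^{n-1}(\log\lambda)^{-C'}$ at one of its endpoints. Finally, choose $\mu_k\geq k$ so large that, for all $d,m\leq k$, these estimates hold and $F\geq k(\log\lambda)^{C'}$ at both endpoints.
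\end{proof}

\section{Products with a spherical factor}\label{s:power}

This section proves Theorem~\ref{t:power}. The Schr\"odinger trace of a product is the product of the traces. We bound the trace of the sphere pointwise and the other two in $L^2$.

Let $n_i=\dim M_i$, $d=\dim S$ and $M_3=S$. For large $\lambda$, put $\Theta_i(t)=\sum e^{it\lambda_j^2}$, where the sum runs over the frequencies $\lambda_j\leq2\lambda$ of $M_i$. Let $\Theta=\Theta_1\Theta_2\Theta_3$.

\begin{lemma}\label{l:trace}
For all $\tau>0$,
$$
\frac1\tau\int_{\tau\leq|t|\leq2\tau}|\Theta(t)|\,dt\leq C\lambda^{n-1}\tau^{1/2}+C\lambda^{n-3}\tau^{-3/2}\log^2\lambda.
$$
\end{lemma}

\begin{proof}
Let $i\in\{1,2\}$. By \cite{Ho}, each unit interval below $2\lambda$ contains $O(\lambda^{n_i-1})$ frequencies of $M_i$. Suppose that $|\lambda_j^2-\lambda_{j'}^2|\leq\tau^{-1}$, and let $p\leq p'$ be the integer parts of $\lambda_j,\lambda_{j'}$. Then $(p'-p-1)p'\leq\tau^{-1}$, which leaves $O(\lambda+\tau^{-1}\log\lambda)$ pairs $(p,p')$. Majorizing the indicator of $[-2\tau,2\tau]$ by a multiple of a Fej\'er kernel, we get
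$$
\int_{|t|\leq2\tau}|\Theta_i|^2dt\leq C\tau\,\#\{(j,j'):|\lambda_j^2-\lambda_{j'}^2|\leq\tau^{-1}\}\leq C\lambda^{2n_i-2}(\tau\lambda+\log\lambda).
$$
The eigenvalues of $S$ are a fixed multiple of $l(l+d-1)$, and their multiplicities are nondecreasing and $O((1+l)^{d-1})$. Van der Corput's estimate \cite[Theorem 2.2]{GK} bounds $\sum_{l\leq x}e^{if(l)}$ by $C(x\tau^{1/2}+\tau^{-1/2})$ when $|f''|\asymp\tau$. With partial summation, this gives
$$
|\Theta_3(t)|\leq C\lambda^{d-1}(\lambda\tau^{1/2}+\tau^{-1/2}),\qquad\tau\leq|t|\leq2\tau.
$$
By Cauchy--Schwarz, the quantity to be estimated is at most $C\lambda^{n-3}\tau^{-3/2}(1+\tau\lambda)(\tau\lambda+\log\lambda)$. This implies the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:power}]
Let $\mathcal N(u)$ count the triples of frequencies, each at most $2\lambda$, whose squares have sum at most $u$. Then $\mathcal N(u)=N(\sqrt u)$ for $0\leq u\leq4\lambda^2$. Fix an even, nonnegative $\varrho\in C_c^\infty((-1,1))$ with integral one. Put $\mathcal N_\tau=\mathcal N*\tau\varrho(\tau\,\cdot)$, and let $\tau_0=\lambda^{-11/10}$ and $\tau_1=\lambda^{-2/3}$. By Fourier inversion, and Lemma~\ref{l:trace} on dyadic intervals,
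\begin{align*}
|\mathcal N_{\tau_1}(u)-\mathcal N_{\tau_0}(u)|&\leq C\int\min\Big\{\frac{t^2}{\tau_0^2},1,\frac{\tau_1^2}{t^2}\Big\}\frac{|\Theta(t)|}{|t|}\,dt\\
&\leq C\lambda^{n-1}\tau_1^{1/2}+C\lambda^{n-3}\tau_0^{-3/2}\log^2\lambda=O(\lambda^{n-4/3}).
\end{align*}

Now let $\lambda^2/2\leq u\leq2\lambda^2$. Then $\mathcal N_{\tau_0}(u)=\int\psi(s)N(s)\,ds$, where $\psi(s)=2s\tau_0\varrho(\tau_0(u-s^2))$ for $s>0$. This is a smooth bump of mass one and width comparable to $\lambda^{1/10}$. Let $\eta$ be a Schwartz function whose Fourier transform equals $1$ near $0$ and has sufficiently small support. By \cite[Proposition 2.1]{DG},
$$
\eta*N(s)=c_Ms^n+O(s^{n-2}),
$$
since $n\geq3$ and the subprincipal symbol of $\sqrt{-\Delta_g}$ vanishes. All moments of $\eta$ of positive order vanish, so replacing $N$ by $\eta*N$ changes $\int\psi N$ by $O(\lambda^{-\infty})$. Since $\varrho$ is even, we obtain
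$$
\mathcal N_{\tau_0}(u)=c_Mu^{n/2}+O(\lambda^{n-2}+\lambda^{n-4}\tau_0^{-2})=c_Mu^{n/2}+O(\lambda^{n-9/5}).
$$
Thus $\mathcal N_{\tau_1}(u)=c_Mu^{n/2}+O(\lambda^{n-4/3})$. By monotonicity,
$$
\mathcal N_{\tau_1}(\lambda^2-\tau_1^{-1})\leq N(\lambda)\leq\mathcal N_{\tau_1}(\lambda^2+\tau_1^{-1}).
$$
The shift by $\tau_1^{-1}$ changes $c_Mu^{n/2}$ by $O(\lambda^{n-4/3})$, and the theorem follows.
\end{proof}

\end{document}
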